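\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}\newcommand{\Pb}{\mathbb P}
\newcommand{\F}{\mathbb F}\newcommand{\K}{\mathbb K}
\newcommand{\cG}{\mathcal G}\newcommand{\cI}{\mathcal I}\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[Algebraic self-similar measures]{Absolute continuity of algebraic self-similar measures above the entropy threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

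\begin{abstract}
We prove that a self-similar measure on $\R^d$ with algebraic coefficients, whose linear parts generate a discrete irreducible group, is absolutely continuous as soon as the ratio of its random walk entropy to its Lyapunov exponent exceeds $d$. This threshold is sharp. In particular, the Bernoulli convolution is absolutely continuous for every rational parameter in $(1/2,1)$. For all irreducible algebraic self-similar measures in dimensions one and two, we replace the squared logarithm in the condition of Kittle and Kogler by a single logarithm with explicit constants. We also show that, for transcendental coefficients, the square in their general theorem is necessary.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The dimension of a self-similar measure is now known in great generality. Absolute continuity, for a given choice of parameters, has mostly been accessible only when the entropy is far larger than the dimension requires. In this paper we reach the exact threshold for a class of algebraic self-similar measures that contains all irreducible homogeneous ones. For instance, the law of $\sum_{n\ge0}\pm(2/3)^n$ is absolutely continuous.

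We write an element of $G=\mathrm{Sim}(\R^d)$ as $g(x)=A(g)x+b(g)$, where the linear part $A(g)$ is $\rho(g)>0$ times an orthogonal matrix. Throughout, $\mu$ is a finitely supported probability measure on $G$ that is \emph{contracting on average}, meaning that $\chi_\mu=\E_{g\sim\mu}[\log\rho(g)]<0$. Its self-similar measure $\nu$ is the unique probability measure on $\R^d$ with $\mu*\nu=\nu$. The random walk entropy and the separation rate are
\[
h_\mu=\inf_{n\geq 1}\tfrac1nH(\mu^{*n})\qquad\text{and}\qquad S_\mu=\limsup_{n\to\infty}-\tfrac1n\log M_n .
\]
Here $M_n$ is the least distance between distinct products of at most $n$ elements of $\supp\mu$. The distance is the sum of the distances between the logarithms of the ratios, between the orthogonal parts and between the translation parts.

Let $\Gamma_\mu$ be the group generated by the $A(g)$ with $g\in\supp\mu$. We call $\mu$ \emph{irreducible} if $\Gamma_\mu$ acts irreducibly on $\R^d$, and \emph{algebraic} if all entries of these $A(g)$ and $b(g)$ are algebraic. An algebraic $\mu$ has $S_\mu<\infty$ \cite[Section 8.2]{KK24}.

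If $h_\mu/|\chi_\mu|<d$, then $\dim\nu<d$ and $\nu$ is singular. Kittle and Kogler \cite[Theorems 1.4 and 2.4]{KK24} proved absolute continuity under the condition
\begin{equation}\label{KK}
\frac{h_\mu}{|\chi_\mu|}>C\Big(\max\Big\{1,\log\frac{S_\mu}{h_\mu}\Big\}\Big)^2,
\end{equation}
where the large constant $C$ depends on $d$ and on quantitative mixing and non-degeneracy properties of $\mu$. They conjectured \cite[Conjecture 1.3]{KK24} that $h_\mu/|\chi_\mu|>d$ suffices for irreducible $\mu$. Our first result proves this for algebraic $\mu$ with discrete $\Gamma_\mu$.

\begin{theorem}\label{thmA}
Let $d\ge1$ and let $\mu$ be algebraic and irreducible, with $\Gamma_\mu$ discrete in $\mathrm{GL}_d(\R)$. Then $\nu$ is absolutely continuous if
\[
\frac{h_\mu}{|\chi_\mu|}>d .
\]
\end{theorem}

The group $\Gamma_\mu$ is discrete when $\mu$ is homogeneous. It is also discrete when the ratios are integer powers of one number and the orthogonal parts generate a finite group. Without discreteness we lose one logarithm. The next theorem covers every irreducible algebraic $\mu$ in dimension $d\le2$, since $\Gamma_\mu$ is then virtually abelian.

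\begin{theorem}\label{thmB}
Let $d\geq1$ and let $\mu$ be algebraic and irreducible, with $\Gamma_\mu$ virtually abelian. Then $\nu$ is absolutely continuous if
\begin{equation}\label{onelog}
\frac{h_\mu}{|\chi_\mu|}>d\Big(1+\log^+\frac{S_\mu}{|\chi_\mu|}\Big).
\end{equation}
\end{theorem}

In this setting $h_\mu\le dS_\mu$ (see Section \ref{secB}). Using $\log x\le x/e$, we see that \eqref{onelog} holds whenever $h_\mu>0$ and
\[
h_\mu/|\chi_\mu|\ge 2d\big(1+\log(dS_\mu/h_\mu)\big).
\]
Thus the square in \eqref{KK} disappears and the constant depends only on $d$.

Some arithmetic hypothesis is needed for both theorems. Indeed, the following examples show that \cite[Theorem 2.4]{KK24} is optimal up to the value of $C$.

\begin{theorem}\label{thmC}
There are $c>0$ and measures $\mu_m$ on $\mathrm{Sim}(\R)$, with all linear parts equal to $1/2$ and $S_{\mu_m}<\infty$, such that $h_{\mu_m}\to\infty$,
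\[
\frac{h_{\mu_m}}{|\chi_{\mu_m}|}\ge c\Big(\max\Big\{1,\log\frac{S_{\mu_m}}{h_{\mu_m}}\Big\}\Big)^2,
\]
and the self-similar measures are singular. Normalised to have mean $0$ and variance $1$, these measures converge to the Gaussian. So, after conjugation, the $\mu_m$ are uniformly non-degenerate in the sense of \cite[Definition 2.1]{KK24}.
\end{theorem}

We do not prove the conjecture for all algebraic $\mu$. The threshold $d$ remains open when $\Gamma_\mu$ is not discrete, and we do not treat groups that are not virtually abelian or the case $h_\mu=d|\chi_\mu|$. The number of maps in Theorem \ref{thmC} grows with $m$, so that theorem does not decide whether \eqref{KK} is optimal for a fixed number of maps.

\subsubsection*{\normalfont\textbf{Real and Complex Bernoulli Convolutions}}
Let $\nu_\lambda$ be the law of $\sum_{n\ge0}\pm\lambda^n$ with fair independent signs, and let $h_\lambda$ be the associated random walk entropy. For algebraic $\lambda$, let $M_\lambda$ be the Mahler measure.

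\begin{corollary}\label{corB}
Let $\lambda\in(1/2,1)$ be algebraic with $h_\lambda>\log\lambda^{-1}$. Then $\nu_\lambda$ is absolutely continuous, with density in $L^p$ for some $p>1$. This applies in each of the following cases:
\begin{enumerate}
\item[(i)] $\lambda$ is not a root of a non-zero polynomial with coefficients in $\{-1,0,1\}$, for example $\lambda$ is rational or, more generally, not an algebraic unit;
\item[(ii)] $\lambda>\min\{2,M_\lambda\}^{-c_0}$, where $c_0>0$ is an absolute constant.
\end{enumerate}
For non-real algebraic $\lambda$ with $|\lambda|<1$, the measure $\nu_\lambda$ is absolutely continuous on $\mathbb C$ if $h_\lambda>2\log|\lambda|^{-1}$.
\end{corollary}

By (ii), Lehmer's conjecture would imply absolute continuity for all algebraic $\lambda$ in some interval $(1-\eps,1)$.

\subsubsection*{\normalfont\textbf{Inhomogeneous Self-Similar Measures in Dimension $1$}}
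The second family below is the first example of \cite{KK24}, where it is treated for sufficiently large $n$.

\begin{corollary}\label{corI}
Let $\mu=\frac12\delta_{g_1}+\frac12\delta_{g_2}$.
\begin{enumerate}
\item[(i)] If $g_1(x)=\lambda x$ and $g_2(x)=\lambda^2x+1$ with $\lambda\in\Q\cap(0,1)$, then $\nu$ is absolutely continuous if and only if $\lambda>2^{-2/3}$.
\item[(ii)] If $g_1(x)=\frac n{n+1}x$ and $g_2(x)=\frac n{n+2}x+1$ for an integer $n\ge10$, then $\nu$ is absolutely continuous.
\end{enumerate}
\end{corollary}

\subsubsection*{\normalfont\textbf{Discussion of other work}}
The measure $\nu_\lambda$ is absolutely continuous for almost every $\lambda\in(1/2,1)$ \cite{Sol95}, and even outside a set of dimension zero \cite{Shm14}. Explicit parameters were found by Garsia \cite{Gar62}, Varj\'u \cite{Var19} and Kittle \cite{Kit21}. Condition \eqref{KK} gives $1-\lambda<c\min\{\log M_\lambda,(\log\log M_\lambda)^{-2}\}$. Recently Kittle and Kogler \cite{KK26a} obtained continuous densities for explicit parameters near $1$, among them $1-1/n$ with $n\ge588$. They also proved that an absolutely continuous self-similar measure of contractions has an $L^p$ density for some $p>1$. The rational parameters covered by these criteria are all close to $1$.

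In the other direction, $\nu_\lambda$ is singular when $\lambda^{-1}$ is Pisot \cite{Erd39}. Singular non-Pisot parameters, and a classification in terms of an infinite approximation condition, were announced in \cite{Ope26b}; see also \cite{CFMZ26}. Simon and V\'ag\'o \cite{SV19} used a category argument to find singular self-similar measures with no exact overlaps and similarity dimension above one. So the conjecture cannot hold for arbitrary real coefficients. What Theorem \ref{thmC} adds is exponential separation at a sharp rate.

The formula $\dim\nu=\min\{1,h_\mu/|\chi_\mu|\}$ on the line is due to Hochman \cite{Hoc14} under exponential separation, and was recently proved for all contracting $\mu$ \cite{Ope26a,KK26b}. For $d\ge3$ and rotations with a spectral gap, see \cite{LV16}.

\section{Main Result and Outline}

\subsection{Main Result}
We say that $\nu$ has \emph{superlogarithmic decay} if for every $B>0$ we have $|\hat\nu(\xi)|\ll_B(\log|\xi|)^{-B}$ as $|\xi|\to\infty$. Algebraicity enters our proofs only through this property and the finiteness of $S_\mu$.

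\begin{theorem}\label{main}
Let $\mu$ be irreducible with $S_\mu<\infty$, and suppose that $\nu$ has superlogarithmic decay. Then $\nu$ is absolutely continuous in each of the following cases:
\begin{enumerate}
\item[(i)] $\Gamma_\mu$ is discrete and $h_\mu>d|\chi_\mu|$;
\item[(ii)] $\Gamma_\mu$ is virtually abelian and \eqref{onelog} holds.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{decay}
Let $\mu$ be algebraic and irreducible, with $\Gamma_\mu$ virtually abelian and $h_\mu>d|\chi_\mu|$. Then $\nu$ has superlogarithmic decay.
\end{theorem}

If $\Gamma_\mu$ is discrete, then each of its elements with ratio different from $1$ generates a subgroup that is cocompact, and so of finite index. Hence $\Gamma_\mu$ is virtually abelian, and Theorems \ref{thmA} and \ref{thmB} follow from these two results.

\subsection{Outline}
We show that the Littlewood--Paley pieces of $\nu$ at frequency $e^J$ have summable $L^1$ norms. The variance summation method of \cite{Kit23,KK24}, which builds on \cite{Hoc14,Var19}, finds about $\log J$ disjoint blocks of the random walk, each of which smooths a little at scale $e^{-J}$. This gives a bound $J^{-c}$, and the purpose of \eqref{KK} is to ensure $c>1$.

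We use the same arrangement of blocks, but we accept a tiny $c$. We ask instead that the smoothing fail only with probability $J^{-1-\eps}$. Outside that event, the early part of the walk has an almost bounded density across the last $J^\delta$ scales. Plancherel's theorem then lets the Fourier decay of the rest of the walk finish the proof. Combining one factor of large dimension with another that has Fourier decay is an idea of Shmerkin \cite{Shm14}, who needed power decay.

A block smooths when its law splits into pairs of points at the right distance, a device that goes back to \cite{Var19}. The mass left unpaired is at most the largest probability of a set that contains no pair. Entropy bounds this probability away from $1$, which leads to (ii). For (i) we show that it is arbitrarily small. The tool is a lemma on random erasures, a variant of the ``It Ain't Over Till It's Over'' theorem of \cite{MOO10}, which we prove by Friedgut's method \cite{Fri98}.

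Theorem \ref{decay} combines the Erd\H os--Kahane recursion with the subspace theorem, which we use as Corvaja and Zannier \cite{CZ02} do for lacunary series. Decay by a fixed power of the logarithm was obtained through digit changes by Varj\'u and Yu \cite{VY22}.

\subsection{Notation}
We abbreviate $h=h_\mu$, $\chi=|\chi_\mu|$ and $\Gamma=\Gamma_\mu$, and fix $R\ge e$ with $\rho\in[R^{-1},R]$ on $\supp\mu$. Implied constants may depend on $\mu$. We use the convention $\hat\nu(\xi)=\int e^{-2\pi i\langle\xi,x\rangle}d\nu(x)$. Let $\gamma_1,\gamma_2,\dots$ be independent with law $\mu$. For $\xi\in\R^d\setminus\{0\}$ put
\[
q_n=\gamma_1\cdots\gamma_n,\qquad \xi_n=A(q_n)^T\xi,\qquad\tau(\xi,u)=\inf\{n\ge0:|\xi_n|\le e^u\}.
\]
We use the following standard facts.
\begin{itemize}
\item We have $\nu=\E[q_\tau\nu]$ for every almost surely finite stopping time $\tau$.
\item There is $\beta_0\in(0,1)$ with $\E[\rho(\gamma_1)^{\beta_0}]<1$. Hence $\sup_n\E|b(q_n)|^{\beta_0}$ and $\int|x|^{\beta_0}d\nu$ are finite.
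\item The first time $\tau_y$ at which $\rho(q_n)\le e^{-y}$ satisfies $\E\tau_y^2\ll(1+y)^2$, and $\tau_y/y\to1/\chi$ in $L^1$.
\item If $\Gamma$ is virtually abelian, then $H(A(q_n))=O(\log n)$.
\item If $g$ is a random word of length $\ell$ in $\supp\mu$ and its inverses, then
\begin{equation}\label{word}
H(g)\ll1+\E\ell .
\end{equation}
\end{itemize}

\subsection{Organisation}
Section \ref{secP} introduces pairs and relates them to entropy. Section \ref{secC} gives the criterion for absolute continuity, and Section \ref{secF} proves Theorem \ref{decay}. Random erasures are studied in Section \ref{secE}, and Theorem \ref{main} is proved in Section \ref{secM}. Section \ref{secX} contains the proofs of the corollaries and of Theorem \ref{thmC}.

\section{Preliminaries}\label{secP}

\subsection{Pairs}
\begin{definition}
Let $\xi\ne0$ and $L\ge2$. Two points $x,x'\in\R^d$ form a \emph{$(\xi,L)$-pair} if
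\[
|\xi|\,|x-x'|\le\tfrac14\qquad\text{and}\qquad|\langle\xi,x-x'\rangle|\ge e^{-L}.
\]
Two similarities form a $(\xi,L)$-pair if their linear parts are equal and their translation parts form a $(\xi,L)$-pair. A set containing no such pair is \emph{$(\xi,L)$-free}. For a countably valued random similarity $g$, let $\alpha_{\xi,L}(g)$ be the supremum of $\Pb[g\in B]$ over all $(\xi,L)$-free sets $B$. Finally, put
\[
a_L(u,v)=\sup\big\{\alpha_{\xi,L}(q_{\tau(\xi,u)}):|\xi|\ge e^v/R\big\}.
\]
\end{definition}

Note that $a_L(u,v)$ is non-increasing in $v$.

\begin{lemma}\label{match}
The law of $g$ is a sum of non-negative multiples of measures $\delta_{g'}+\delta_{g''}$, where $g',g''$ is a $(\xi,L)$-pair, and of a non-negative remainder of mass at most $\alpha_{\xi,L}(g)$.
\end{lemma}
\begin{proof}
Enumerate the pairs of atoms, and subtract in turn the largest possible multiple of each $\delta_{g'}+\delta_{g''}$. The atoms of what remains form a free set.
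\end{proof}

\begin{lemma}\label{place}
Let $\sigma$ and $\sigma'$ be finite stopping times, and let $\sigma''$ be $\sigma'$ evaluated on $\gamma_{\sigma+1},\gamma_{\sigma+2},\dots$. Then, with $\alpha_{\xi',L}(q_{\sigma'})$ regarded as a function of $\xi'$,
\[
\alpha_{\xi,L}(q_{\tau(\xi,u)})\le\E\big[\alpha_{\xi_\sigma,L}(q_{\sigma'})\big]+\Pb[\tau(\xi,u)<\sigma+\sigma''].
\]
\end{lemma}
\begin{proof}
Condition on $\gamma_1,\dots,\gamma_\sigma$ and on the steps after time $\sigma+\sigma''$. Then $g=q_\sigma^{-1}q_{\sigma+\sigma''}$ still has the law of $q_{\sigma'}$. When $\tau(\xi,u)\ge\sigma+\sigma''$, we have $q_{\tau(\xi,u)}=q_\sigma g\tilde g$, where $\tilde g$ depends on $g$ only through $A(g)$. The map $g\mapsto q_\sigma g\tilde g$ sends $(\xi_\sigma,L)$-pairs to $(\xi,L)$-pairs. So the preimage of a $(\xi,L)$-free set is $(\xi_\sigma,L)$-free.
\end{proof}

\subsection{Entropy}
For a finitely valued random vector $X$ and a $\sigma$-algebra $\cG$, define
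\[
H_s(X|\cG)=H(\lfloor e^sX\rfloor\,|\,\cG),\qquad
\Psi_{\xi,L}(X|\cG)=H\big(\lfloor e^L\langle\xi,X\rangle\rfloor\ \big|\ \lfloor|\xi|X\rfloor,\cG\big),
\]
with integer parts taken coordinatewise. The following properties hold, with constants independent of $X$, $\cG$, $s$ and $L$.
\begin{enumerate}
\item[(E1)] Conditioning further on a discrete variable $\iota$ lowers $\Psi_{\xi,L}$ by at most $H(\iota)$.
\item[(E2)] If on an event $E\in\cG$ the conditional law of $X$ is carried by a $(\xi,L)$-free set, then $\Psi_{\xi,L}(X|\cG)\le\Pb[E^c]L+O(1)$.
\item[(E3)] Let $\xi^1,\dots,\xi^d$ satisfy $|\log|\xi^i|-s|\le\ell$ and $|\det(\xi^i/|\xi^i|)|\ge\eta$. Then
\[
H_{s+L}(X|\cG)-H_s(X|\cG)\le\sum_i\Psi_{\xi^i,L}(X|\cG)+O_{\ell,\eta}(1).
\]
\end{enumerate}
Property (E1) is the chain rule. For (E2), note that $\lfloor e^L\langle\xi,x\rangle\rfloor$ takes $O(e^L)$ values on a cube of side $|\xi|^{-1}$, and only $O(1)$ values on a free subset of it. For (E3), note that $\lfloor e^sX\rfloor$ determines each $\lfloor|\xi^i|X\rfloor$ up to boundedly many choices. Likewise, the $\lfloor e^L\langle\xi^i,X\rangle\rfloor$ together determine $\lfloor e^{s+L}X\rfloor$ up to boundedly many choices.

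The next lemma moves a block to the scale and direction in which it has entropy.

\begin{lemma}\label{steer}
Let $\mu$ be irreducible. For every $\eps>0$ there is $C_\eps$ with the following property. Let $X,\cG,s,L$ be as above, and call $\xi'\neq0$ \emph{good} if
\[
\Psi_{\xi',L}(X|\cG)\ge\tfrac1d\big(H_{s+L}(X|\cG)-H_s(X|\cG)\big)-C_\eps .
\]
Let $\sigma'$ be a finite stopping time with $\Pb[\min_{k\le\sigma'}\rho(q_k)\le e^{-y}]\le\eps$, and suppose that $\alpha_{\xi',L}(q_{\sigma'})\le\alpha$ for all good $\xi'$. Then $a_L(u,s)\le\alpha+2\eps$ for all $u\le s-y-C_\eps$.
\end{lemma}
\begin{proof}
By irreducibility and compactness there are $\eta\in(0,1)$ and finitely many words in $\supp\mu$ such that, for any direction and any hyperplane, one of the words moves the direction to distance more than $\eta$ from the hyperplane. So there is $n_0=n_0(\eps)$ such that, for any $\xi$ and any hyperplane, with probability at least $1-\eps$ some $\xi_n/|\xi_n|$ with $n\le n_0$ is at distance more than $\eta$ from it.

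Put $\ell=(n_0+1)\log R$, and consider the $\xi'$ with $|\log|\xi'|-s|\le\ell$ that are not good. If $C_\eps$ is large, their directions all lie within $\eta$ of one hyperplane. Otherwise we could choose $d$ of them successively, with determinant of the directions at least $\eta^d$, contradicting (E3).

Now let $|\xi|\ge e^s/R$. Let $\sigma$ be the first time in $[\tau(\xi,s),\tau(\xi,s)+n_0]$ at which $\xi_\sigma$ is good, or the right endpoint if there is none. Then $\xi_\sigma$ is good with probability at least $1-\eps$, and $|\xi_n|\ge e^{s-\ell}$ for all $n\le\sigma$. Take $C_\eps>\ell$ and apply Lemma \ref{place}.
\end{proof}

\section{From Pairs to Absolute Continuity}\label{secC}

\begin{proposition}\label{crit}
Suppose that $\nu$ has superlogarithmic decay. Suppose also that there are $K>1$, $\eps>0$ and $L\ge2$ such that for every large $t$ there exist $t^\eps\le u_0<u_1<\dots<u_m\le t$ with
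\begin{equation}\label{hyp}
\prod_{i=1}^m\big(a_L(u_{i-1},u_i)+L^{-1}\big)\le t^{-K}.
\end{equation}
Then $\nu$ is absolutely continuous.
\end{proposition}

\begin{proof}
For the kernels below we write $f_j(x)=e^{dj}f(e^jx)$. Let $\varphi$ be a Schwartz function with $\hat\varphi=1$ on $\{|\xi|\le1\}$ and $\hat\varphi=0$ on $\{|\xi|\ge2\}$, and put $\psi=\varphi-\varphi_{-1}$. It suffices to prove that $\sum_{J\ge1}\|\psi_J*\nu\|_1<\infty$.

Fix a function $k\asymp(1+|x|)^{-d-1}$ whose Fourier transform is supported in the unit ball. One may take $k=(1+|x|)^{-d-1}*|\phi|^2$, where $\hat\phi\ne0$ is smooth with small support. Splitting the convolution integral at $|y|=|x|/2$ shows that $k_j*k_i\ll k_i$ for $i\le j$.

Put $K_1=(K+1)/2$. Let $\delta\in(0,\min\{\eps,1\})$ be small, as specified below. For large $J$ set $T=\lfloor J^\delta\rfloor$ and $I=J-T$, and let $\tau$ be the first time at which $\rho(q_n)\le e^{-I}$. For each value $A$ of $A(q_\tau)$, let $\sigma_A$ be the measure $\Pb[b(q_\tau)\in\cdot\,,A(q_\tau)=A]$. Then $\nu=\sum_A\sigma_A*A\nu$.

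\emph{Step 1. There is $c>0$, independent of $\delta$, such that for $I<j\le J$,}
\begin{equation}\label{step1}
|\psi_j*\sigma_A|\ll J^{-c}\,k_j*\sigma_A+E_{j,A},\qquad\text{where } E_{j,A}\ge0,\quad\sum_A\|E_{j,A}\|_1\ll J^{-K_1}.
\end{equation}
By a finite partition of unity, it suffices to prove this with $\psi$ replaced by a Schwartz function $\psi'$ whose Fourier transform is supported in a ball of radius $e^{-L}|\xi'|$ about a point $\xi'$ with $e^{-1}\le|\xi'|\le2$.

Put $\xi=e^j\xi'$, take the $u_i$ given for $t=J/2$, and write $\tau_i=\tau(\xi,u_i)$. Since $|\xi_\tau|\le2e^T\le e^{u_0}$, we have $\tau_m\le\dots\le\tau_0\le\tau$. Given the past, the law of the block $q_{\tau_i}^{-1}q_{\tau_{i-1}}$ depends only on $\xi_{\tau_i}$, and $|\xi_{\tau_i}|\geq e^{u_i}/R$. By Lemma \ref{match} we may sample this block in two stages. First we select either a $(\xi_{\tau_i},L)$-pair, which we call a success, or a single element. In case of success we then toss a fair coin to choose a member of the pair. The conditional probability of failure is at most $a_L(u_{i-1},u_i)$. The coins do not affect linear parts. So they are independent of all the selections, of $q_{\tau_m}$ and of $q_{\tau_0}^{-1}q_\tau$.

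The number $N$ of successes satisfies $\E[L^{-N}]\le t^{-K}$ by \eqref{hyp}. With $N_0=\lfloor(K-K_1)\log J/\log L\rfloor$ we get $\Pb[N<N_0]\ll J^{-K_1}$. The contribution of this event is $E_{j,A}$.

On the event $N\ge N_0$, condition on everything except the coins of the first $N_0$ successes. Then $A(q_\tau)$ is fixed, and the law $\beta$ of $b(q_\tau)$ is that of $b_0+\frac12\sum_{i\le N_0}\pm v_i$, where $|v_i|\le1/(4|\xi|)$ and $|\langle\xi,v_i\rangle|\ge e^{-L}$. For $\xi''$ in the support of $\widehat{\psi'_j}$ we have $\frac34e^{-L}\le|\langle\xi'',v_i\rangle|\le\frac12$. Hence $|\hat\beta(\xi'')|\ll J^{-3c}$ for some $c=c(K,L)>0$.

Translate and rescale so that $b_0=0$ and $j=0$. Then $\beta$ is supported in the ball of radius $N_0$, and
\begin{align*}
|\psi'*\beta(x)|&\ll\min\{J^{-3c},\,N_0^{2d+2}(1+|x|)^{-2d-2}\}\le J^{-3c/2}N_0^{d+1}(1+|x|)^{-d-1},\\
k*\beta(x)&\gg N_0^{-d-1}(1+|x|)^{-d-1}.
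\end{align*}
As $N_0\ll\log J$, this gives $|\psi'*\beta|\ll J^{-c}k*\beta$. Averaging proves \eqref{step1}.

\emph{Step 2. If $\delta<c$, then}
\begin{equation}\label{step2}
k_J*\sigma_A\ll T\,k_I*\sigma_A+E_A,\qquad\text{where } E_A\geq0,\quad\sum_A\|E_A\|_1\ll T^2J^{-K_1}.
\end{equation}
For $I<j\le J$ we have $k_j=k_j*\varphi_j=k_j*\varphi_I+\sum_{I<i\le j}k_j*\psi_i$. Put $F=\sum_{I<j\le J}k_j*\sigma_A$. By \eqref{step1} and $|\varphi|\ll k$,
\[
k_j*\sigma_A\ll k_I*\sigma_A+J^{-c}F+\sum_{I<i\le j}k_j*E_{i,A}.
\]
Sum over $j$. Since $TJ^{-c}\to0$, the term containing $F$ can be absorbed into the left side, and \eqref{step2} follows.

\emph{Step 3.} Put $m_A=\psi_J*A\nu$, so that $\psi_J*\nu=\sum_A(\varphi_{J+1}*\sigma_A)*m_A$. By \eqref{step2} we can write $\varphi_{J+1}*\sigma_A=f+f'$ with $|f|\ll Tk_I*\sigma_A$ and $|f'|\ll E_A$. The terms $f'*m_A$ have total $L^1$ norm $O(T^2J^{-K_1})$. Next,
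\[
f=\int f^y\,d\sigma_A(y),\qquad\text{where}\quad f^y=\frac{f\,k_I(\cdot-y)}{k_I*\sigma_A},\quad|f^y|\ll Tk_I(\cdot-y).
\]
Rescale by $e^I$. Then $m_A$ becomes $\psi_T*A'\nu$, where $A'$ has ratio in $[R^{-1},1]$. Its Fourier transform is $O_B(T^{-B})$ for every $B$, and its $L^1$ norm outside the ball of radius $D\geq1$ is $O(D^{-\beta_0})$. Use Cauchy--Schwarz and Plancherel on the ball of radius $2D$ about $y$, and the tail bounds outside it. This gives
\[
\|f^y*m_A\|_1\ll_BT\big(D^{d/2}T^{-B}+D^{-\beta_0}\big).
\]
With $D=J^{3/\beta_0}$ and $B$ large, the right side is $O(J^{-2})$. Hence $\|\psi_J*\nu\|_1\ll J^{-2}+J^{2\delta-K_1}$, which is summable when $\delta$ is small.
\end{proof}

\section{Fourier Decay}\label{secF}

In this section we prove Theorem \ref{decay}.

\subsection{Sums of $\cS$-units}
For a number field $\F$, normalise the absolute values $\|\cdot\|_v$ so that the product formula holds and $\hgt(x)=\sum_v\log^+\|x\|_v$ is the absolute logarithmic height. We need the following consequence of the subspace theorem.

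\begin{theorem}[{\cite[Theorem 2]{Eve84}; see also \cite[Chapter 6]{EG15}}]
Let $\cS$ be a finite set of places of $\F$ containing the infinite ones, and let $v\in\cS$, $r\ge0$ and $\eps>0$. There is $c>0$ such that all $\cS$-integers $x_0,\dots,x_r$ with no vanishing non-empty subsum satisfy
\[
\|x_0+\dots+x_r\|_v\prod_{i}\prod_{w\in\cS}\|x_i\|_w\ \ge\ c\,\max_i\|x_i\|_v\Big(\prod_{w\in\cS}\max_i\|x_i\|_w\Big)^{-\eps}.
\]
\end{theorem}

Suppose that $x_0$ is an $\cS$-integer, that $x_1,\dots,x_r$ are $\cS$-units and that $z=\sum x_i\ne0$. Apply the theorem to a shortest subsum equal to $z$. For $x_0\ne0$ we have $\|x_0\|_v\ge e^{-\hgt(x_0)}$ and $\prod_{w\in\cS}\|x_0\|_w\le e^{\hgt(x_0)}$. So we obtain
\begin{equation}\label{sunit}
\log\|z\|_v\ge\min\Big\{0,\min_{i\ge1}\log\|x_i\|_v\Big\}-2\hgt(x_0)-\eps\sum_{i\ge0}\hgt(x_i)-O_{r,\eps}(1).
\end{equation}

\subsection{A second contracting direction}
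Let $Z$ be a free abelian normal subgroup of finite index in $\Gamma$. Write $A(q_k)=\zeta_k\theta_k$, with $\zeta_k\in Z$ and $\theta_k$ in a fixed set of coset representatives. Then $(\theta_k)$ is an irreducible finite Markov chain, and the increments of $\zeta_k$ are functions of $(\theta_{k-1},\gamma_k)$. By the standard deviation bounds for such chains, there is $\bar\zeta\in Z\otimes\R$ such that the event
\[
\mathcal E_T=\Big\{\max_{k\le T}|\zeta_k-k\bar\zeta|\le T^{2/3}\Big\}
\]
has probability $1-O(e^{-cT^{1/3}})$. Splitting off $\gamma_1$ in the almost sure limit $\zeta_k/k\to\bar\zeta$ shows that $\bar\zeta$ is invariant under conjugation by $\Gamma$. Hence, on $\mathcal E_T$ and for $k\le l\le T$,
\begin{equation}\label{lln}
A_{k,l}:=A(\gamma_{k+1}\cdots\gamma_l)=\theta_{k,l}\zeta_{k,l},\qquad\zeta_{k,l}=(l-k)\bar\zeta+O(T^{2/3}),
\end{equation}
where $\zeta_{k,l}\in Z$ and $\theta_{k,l}=\theta_k^{-1}\theta_l$ lies in a fixed finite set.

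Let $\K\subset\R$ be the number field generated by the coefficients of $\mu$. Put
\[
\mathcal D_m=\{b(g)-b(g'):g,g'\in\supp\mu^{*m},\ A(g)=A(g')\}.
\]
Then $\mathcal D_m\subset\mathcal D_{m+1}$, and $A(g)\mathcal D_m\subset\mathcal D_{m+1}$ for $g\in\supp\mu$. So the $\Q$-span $W\subset\K^d$ of all the $\mathcal D_m$ is $\Gamma$-invariant, and it has a $\Q$-basis $e_1,\dots,e_N$ inside one $\mathcal D_m$.

Each element of $Z$ is diagonalisable with algebraic eigenvalues, and so is annihilated by a square-free rational polynomial. Thus $Z$ acts completely reducibly on the $\Q$-vector space $\K^d$. It is diagonalisable on $W_\F=W\otimes_\Q\F$ for some number field $\F$ with $\K\subset\F\subset\mathbb C$. Let $\pr:W_\F\to\F^d$ be the natural $\Gamma$-equivariant map, and let $\infty$ be the place given by the inclusion $\F\subset\mathbb C$.

For a character $\phi$ of $Z$ occurring in $W_\F$ and a place $v$, extend $\log\|\phi(\cdot)\|_v$ linearly to $Z\otimes\R$, and let $\chi_v(\phi)$ be its value at $\bar\zeta$. Call a non-zero eigenvector $w\in W_\F$ with character $\phi$ \emph{admissible} if there is a place $v$ with $\chi_v(\phi)<0$ such that either $v$ is finite, or $v=\infty$ and $\pr(w)=0$. Since $\bar\zeta$ is invariant under conjugation, $\Gamma$ permutes the admissible vectors.

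\begin{lemma}\label{adm}
Admissible vectors exist.
\end{lemma}
\begin{proof}
Suppose not. Then $\chi_v(\phi)\ge0$ for all $\phi$ and all finite $v$. Moreover $\pr$ is injective on the sum $W^-$ of the eigenspaces with $\chi_\infty(\phi)<0$. So $\dim W^-\le d$, and $|\phi|=\rho$ for the characters occurring in $W^-$. The complex span of $W^-$ is stable under complex conjugation.

Let $P:\K^d\to W$ be a $\Q$-linear projection commuting with $Z$. Given $A(q_n)$, the vector $b(q_n)$ lies in one coset of $W$. So $q_n$ is determined by $A(q_n)$ together with
\[
x=\zeta_n^{-1}Pb(q_n)=\sum_{k<n}\zeta_n^{-1}\zeta_kP\big(\theta_kb(\gamma_{k+1})\big).
\]
On $\mathcal E_n$, the coordinates of $x$ in an eigenbasis are at most $e^{O(n^{2/3})}$ at every finite place, and they are integral outside a fixed finite set of places. So the coordinates of $x$ in the basis $(e_i)$ have a common non-random denominator of size $e^{o(n)}$. At $\infty$, the vector $x$ lies within $e^{o(n)}$ of a ball of radius $e^{\chi n+o(n)}$ in a real subspace of dimension at most $d$. Hence $x$ takes at most $e^{d\chi n+o(n)}$ values on $\mathcal E_n$. It follows that $H(q_n)\le d\chi n+o(n)$, contradicting $h>d\chi$.
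\end{proof}

Let $V\ne0$ be the span of the admissible vectors, and fix a basis of $V$ consisting of admissible vectors. Let $W_1$ be the smallest $\Q$-subspace of $W$ with $V\subset W_1\otimes\F$. It is non-zero and $\Gamma$-invariant, so by irreducibility it spans $\R^d$ over $\R$.

\subsection{Proof of Theorem \ref{decay}}
From now on one step of the walk means $m$ steps, so that $e_i\in\mathcal D_1$ for all $i$. We keep $\Gamma$, $Z$ and $W$. Then \eqref{lln} remains valid, with $\bar\zeta$, $\chi$ and the $\chi_v$ multiplied by $m$.

Let $|\xi|$ be large and put $T=\lfloor\log|\xi|/\chi\rfloor$. On $\mathcal E_T$ we have $\log|\xi_k|=\chi(T-k)+O(T^{2/3})$ for $k\le T$. Let $y_k$ be the linear form $\langle\xi_k,\cdot\rangle$ on $W$. Let $n_k$ be the rational linear form on $W$ such that $n_k(e_i)$ is a nearest integer to $y_k(e_i)$ for each $i$. Since $y_k=y_{k-1}\circ A(\gamma_k)$, the forms
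\[
c_k=n_k-n_{k-1}\circ A(\gamma_k)
\]
are bounded and have bounded denominators. So they lie in a fixed finite set. For the same reason there is $\eta>0$ such that $c_k\ne0$ implies that $k-1$ or $k$ is \emph{far}. Here $k$ is far if some $y_k(e_i)$ is at distance at least $\eta$ from $\Z$. We extend all these forms linearly to $W_\F$.

\emph{Claim. There is an integer $C_1$ with the following property. Let $r,C\geq1$ be fixed, let $T$ be large, and suppose that $\mathcal E_T$ holds. Let $U\ge T^{3/4}$, $l=T-U$ and $0\le a<a'\le l$, with $l-a\le CU$. If $c_k=0$ for $a<k\le a'$, and $c_k\ne0$ for at most $r$ indices $k\in(a',l]$, then $a'-a<C_1U$.}

By telescoping, $n_a\circ A_{a,l}=n_l-\sum_{a'<k\le l}c_k\circ A_{k,l}$. Evaluate this at a vector $w$ of the chosen basis of $V$, with character $\phi$ and place $v$:
\[
z:=\phi(\zeta_{a,l})\,n_a(\theta_{a,l}w)=n_l(w)-\sum_{a'<k\le l}\phi(\zeta_{k,l})\,c_k(\theta_{k,l}w).
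\]
We have $\|n_a(\theta_{a,l}w)\|_v\ll1$. For finite $v$ this holds because the $n_a(e_i)$ are integers. For $v=\infty$ it holds because $y_a(\theta_{a,l}w)=\langle\xi_a,\theta_{a,l}\pr(w)\rangle=0$ and $n_a-y_a$ is bounded. Therefore
\[
\log\|z\|_v\le(l-a)\chi_v(\phi)+o(U).
\]

For a fixed finite set $\cS$ of places, $n_l(w)$ is an $\cS$-integer of height $O(U)$. The non-zero terms of the sum are $\cS$-units of height $O(CU)$, and for each of them $\log\|\cdot\|_v\ge(l-a')\chi_v(\phi)-o(U)$. If $z\ne0$, then \eqref{sunit} with $\eps=1/(rC)$ gives
\[
\log\|z\|_v\ge(l-a')\chi_v(\phi)-O(U)
\]
for large $T$, with an implied constant independent of $r$ and $C$. As $\chi_v(\phi)<0$, the two bounds give $a'-a<C_1U$ for a suitable $C_1$.

It remains to exclude the case where $z=0$ for every basis vector $w$. In that case $n_a$ vanishes on $A_{a,l}V=V$. Being rational, it vanishes on $W_1$. So $y_a$ is bounded on a fixed basis of $W_1$, and thus $|\xi_a|\ll1$. This contradicts $\log|\xi_a|\ge\chi U-o(U)$, and the claim is proved.

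Take $C=(r+1)(C_1+1)$. If at most $r$ of the $c_k$ with $T-(C+1)U<k\le T-U$ were non-zero, there would be a run of at least $C_1U$ zeros, which the claim forbids. We apply this with $U=\lceil T^{3/4}\rceil(C+1)^i$ for $i=0,1,\dots$, as long as $(C+1)U\le T$. This yields at least $r\log T/(5\log(C+1))$ non-zero $c_k$. Since $r$ is arbitrary, for every $B$ and all large $T$ the number $N_T$ of far indices $k<T$ is at least $B\log T$ on $\mathcal E_T$.

Let $\beta_A$ be the law of $b(\gamma_1)$ given $A(\gamma_1)=A$. Conditioning on the linear parts gives
\[
|\hat\nu(\xi)|\le\E[\Pi],\qquad\text{where}\quad\Pi=\prod_{k=1}^T|\hat\beta_{A(\gamma_k)}(\xi_{k-1})| .
\]
Each $e_i$ is a difference of two atoms of some $\beta_A$. So if $k-1$ is far, the $k$-th factor has expectation at most $1-c'$ given the past, where $c'>0$ is fixed. Thus $\E[(1-c')^{-N_T}\Pi]\le1$, and
\[
|\hat\nu(\xi)|\le(1-c')^{B\log T}+\Pb[\mathcal E_T^c].
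\]
As $B$ is arbitrary, the theorem follows.\qed

\section{Random Erasures}\label{secE}

Let $w=(w_1,\dots,w_n)$ have independent coordinates with a common law on a finite set $\Omega$, each point of which has mass at least $p_0>0$. Fix $\delta\in(0,1/2)$. Let $\cI\subset\{1,\dots,n\}$ contain each index independently with probability $1-\delta$, independently of $w$. We write $w_D$ for the restriction of $w$ to a set $D$.

\begin{lemma}\label{erase}
For all $\eps,\eta\in(0,1)$ there is $N=N(p_0,\delta,\eps,\eta)$ with the following property. For every $n$ and every $B\subset\Omega^n$ with $\Pb[w\in B]\ge\eps$, there is a set $D$ of at most $N$ indices such that
\[
\Pb[w\in B\,|\,\cI,w_{\cI\setminus D}]\ge1/N
\]
with probability at least $1-\eta$.
\end{lemma}

\begin{proof}
In this proof implied constants depend only on $p_0$ and $\delta$. Let $\cI'$ be a random set of density $p$. Let $x\in(\Omega\cup\{?\})^n$ be $w$ with the coordinates outside $\cI'$ replaced by the symbol $?$. Put $f(x)=\Pb[w\in B|x]$, a function that does not depend on $p$, and put $F=f^\beta$ with $\beta\in(0,1/2]$ to be chosen. Let $x^j$ be $x$ with its $j$-th coordinate replaced by $?$, and put $\partial_jF=F(x)-F(x^j)$. Then
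\[
p\,\frac d{dp}\E F=\sum_j\E\,\partial_jF .
\]
Since $0\le F\le1$, we can fix $p\in[1-\delta,1-\delta/2]$ with $-\sum_j\E\,\partial_jF\le2/\delta$.

Let $y_j=f(x)/f(x^j)\in[0,1/p_0]$, with $0/0=1$. Its mean given the other coordinates is $1$. So, with $g(y)=1-y^\beta+\beta(y-1)\ge0$,
\[
\sum_j\E[F(x^j)g(y_j)]=-\sum_j\E\,\partial_jF\le2/\delta .
\]
For $y\le1/16$ we have $1-y^\beta\ge3\beta/2$, and so $1-y^\beta\le3g(y)$. For $1/16\le y\le1/p_0$ we have $g(y)\gg\beta(y-1)^2$ and $|1-y^\beta|\le16\beta|y-1|$, and so $(1-y^\beta)^2\ll\beta g(y)$. Splitting according to whether $y_j\le1/16$, we get $\partial_jF=r_j+s_j$ with
\[
|r_j|\le1,\qquad\sum_j\|r_j\|_1\ll1,\qquad\sum_j\|s_j\|_2^2\ll\beta .
\]
Let $D=\{j:\|r_j\|_1\ge\beta^3\}$, so that $|D|\ll\beta^{-3}$. For $j\notin D$ we have $\|r_j\|_{3/2}^2\le\|r_j\|_1^{4/3}\le\beta\|r_j\|_1$. Hence $\sum_{j\notin D}\|\partial_jF\|_{3/2}^2\ll\beta$.

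Let $F=\sum_VF_V$ be the orthogonal (Efron--Stein) decomposition, indexed by sets $V$ of coordinates. For $j\in V$ we have $F_V=(\partial_jF)_V$. So $\sum_V|V|\|F_V\|_2^2\le\sum_j\|\partial_jF\|_2^2\ll1$. Hypercontractivity on finite product spaces \cite[Chapter 10]{OD14} gives $\lambda=\lambda(p_0,\delta)\in(0,1)$ such that $\sum_V\lambda^{|V|}\|u_V\|_2^2\le\|u\|_{3/2}^2$ for every function $u$. Therefore, for every $k\geq1$,
\[
\E\Var(F|x_D)=\sum_{V\not\subset D}\|F_V\|_2^2\ll\frac1k+\lambda^{-k}\sum_{j\notin D}\|\partial_jF\|_{3/2}^2\ll\frac1k+\lambda^{-k}\beta .
\]
Choose first $k$ and then $\beta$ so that $\E\Var(F|x_D)\le\eps^3\eta/64$.

Since $\E F\ge\E f\ge\eps$, we have $\E[F|x_D]\ge\eps/2$ with probability at least $\eps/2$. So there is a value $z$ of $x_D$ for which the conditional mean of $F$ is at least $\eps/2$ and the conditional variance is at most $\eps^2\eta/32$. By Chebyshev's inequality, $F(z,x_{D^c})\ge\eps/4$ with probability at least $1-\eta/2$. Erasing the coordinates in $D$ multiplies $f$ by at least $p_0^{|D|}$. Thus, with probability at least $1-\eta/2$,
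\[
\Pb[w\in B\,|\,\cI',w_{\cI'\setminus D}]\ge p_0^{|D|}(\eps/4)^{1/\beta}.
\]
Finally, couple the random sets so that $\cI\subset\cI'$, and take the conditional expectation given $\cI$ and $w_{\cI\setminus D}$. By Markov's inequality, half of this lower bound survives with probability at least $1-\eta$.
\end{proof}

Now let $\omega_i$ be a fixed function of $w_i$, and write $\omega=(\omega_i)$. Let $Y_i:\Omega\to\R^d$ be arbitrary maps, and put $X=\sum_{i\in\cI}Y_i(w_i)$.

\begin{lemma}\label{robust}
Let $B\subset\Omega^n$ have probability at least $\eps$. Suppose that, for each value of $\omega$, the sums $\sum_{i=1}^nY_i(w_i)$ over the $w\in B$ with this value form a $(\xi,L)$-free set. Then for every $\eta\in(0,1)$,
\[
\Psi_{\xi,L}(X|\cI,\omega)\le2\eta L+O_{p_0,\delta,\eps,\eta}(1).
\]
\end{lemma}
\begin{proof}
Take $N$ and $D$ from Lemma \ref{erase}, and choose $N'$ with $(1-1/N)^{N'}\le\eta$. Let $v^1,\dots,v^{N'}$ be copies of $w$, independent of each other and of $(w,\cI)$. Let $w^l$ agree with $w$ on $\cI\setminus D$ and with $v^l$ elsewhere. Let $\iota$ be the least $l$ with $w^l\in B$, or $0$ if there is none. Then $\Pb[\iota=0]\le2\eta$.

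Conditioning on the $v^l$ does not change $\Psi_{\xi,L}$. By (E1), conditioning further on $w_D$ and $\iota$ lowers it by at most $N\log|\Omega|+\log(N'+1)$. If $\iota\ne0$, the conditioning determines both $\omega(w^\iota)$ and $X-\sum_iY_i(w_i^\iota)$. So $X$ lies in a translate of a free set, and (E2) applies.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secM}

\subsection{Discrete linear parts}

\begin{proposition}\label{discrete}
Let $\mu$ be irreducible, with $\Gamma$ discrete, $S_\mu<\infty$ and $h>d\chi$. There is $C>1$ such that for every $\eps>0$ and every sufficiently large $L$, we have $a_L(u,Cu)\le3\eps$ for all sufficiently large $u$.
\end{proposition}

The point is that $C$ does not depend on $\eps$. To deduce Theorem \ref{main}(i), take $\eps=C^{-4}/4$ and a large $L\ge1/\eps$. Put $u_i=C^it^{1/2}$ for $0\le i\le\log t/(2\log C)$. The product in \eqref{hyp} is then at most $C^4t^{-2}$, so Proposition \ref{crit} applies.

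\begin{proof}
\emph{Step 1: independent digits.} This is the only step that uses discreteness. For homogeneous $\mu$ one can simply take $w_i=\gamma_{i+1}$ and $\omega$ constant. In general we use regeneration.

Let $\delta>0$ be small. The set $\Theta_0=\{\theta\in\Gamma:R^{-1}<\rho(\theta)\le1\}$ is finite. Take $\Lambda\in\Gamma$ with $\kappa=-\log\rho(\Lambda)\ge\log R$. For $\theta_0\in\Theta_0$ define
\[
\tau_k=\inf\{j\geq0:\rho(\theta_0A(q_j))\le e^{-k\kappa}\},\qquad\theta_k=\Lambda^{-k}\theta_0A(q_{\tau_k})\in\Theta_0 .
\]
Given the walk up to time $\tau_k$, the law of $q_{\tau_k}^{-1}q_{\tau_{k+1}}$ depends only on $\theta_k$. So $(\theta_k)$ is a Markov chain on $\Theta_0$. Choose $\theta_0$ recurrent. Replacing $\Lambda$ by a suitable large power, we may assume that the chain stays in a set $\Theta$ carrying a probability vector $\varpi$, and that its transition probabilities satisfy $P(\theta,\theta')\ge(1-\delta)\varpi(\theta')$ on $\Theta$.

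Put $m=\lceil1/\delta\rceil$, and for $0\le i<n$ define
\[
f_i=q_{\tau_{im}}^{-1}q_{\tau_{im+1}},\qquad g_i=q_{\tau_{im+1}}^{-1}q_{\tau_{(i+1)m}},\qquad q=q_{\tau_{nm}}=f_0g_0\cdots f_{n-1}g_{n-1}.
\]
Given the walk, mark each $i$ independently with probability $(1-\delta)\varpi(\theta_{im+1})/P(\theta_{im},\theta_{im+1})$. Choose a finite set $\mathcal A\subset G$ with $\Pb[g_i\notin\mathcal A|\theta_{im+1}]\le\delta$. Call $i$ \emph{active} if it is marked and $g_i\in\mathcal A$. For active $i$ put
\[
w_i=(\theta_{im+1},g_i),\qquad\omega_i=(\theta_{im+1},A(g_i)),\qquad Y_i(w_i)=\theta_0^{-1}\Lambda^{im+1}\theta_{im+1}b(g_i).
\]
For inactive $i$ put $w_i=\omega_i=*$ and $Y_i(w_i)=0$. Given the past, the probability that $i$ is marked and $\theta_{im+1}=\theta$ equals $(1-\delta)\varpi(\theta)$. So the $w_i$ are independent and identically distributed on a finite set.

Let $\mathcal Z$ consist of $\omega$, all the $f_i$, and the $g_i$ with $i$ inactive. It determines all the states $\theta_{im}$ and $\theta_{im+1}$, as well as $A(q)$ and $b(q)-\sum_iY_i(w_i)$. Given $\mathcal Z$, the active $g_i$ are independent, and their laws depend only on the $\omega_i$. Thus $\mathcal Z$ and $w$ are conditionally independent given $\omega$.

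Let $\cI$ and $X$ be as in Section \ref{secE}, and let $\cG$ be generated by $\cI$ and $\omega$. Suppose that $q$ lies in some $(\xi,L)$-free set with probability more than $\eps$. For each $\omega$, fix a value of $\mathcal Z$ for which the conditional probability of this event is at least its mean given $\omega$. The $w$ for which the resulting $q$ lies in the free set form a set $B$ as in Lemma \ref{robust}. Hence, uniformly in $n$, $\xi$ and $L$,
\begin{equation}\label{dich}
\alpha_{\xi,L}(q)>\eps\quad\Longrightarrow\quad\Psi_{\xi,L}(X|\cG)\le2\eta L+O_{\delta,\eps,\eta}(1).
\end{equation}

\emph{Step 2: the entropy of $X$.} Put $y=nm\kappa$ and $n'=\lfloor y/\chi\rfloor$. Since $\E|\tau_{nm}-n'|=o(y)$, the bound \eqref{word} gives
\[
H(q)\ge H(q_{n'})-o(y)\ge hy/\chi-o(y).
\]
The element $q$ is determined by $X$, $\cI$, $\omega$, the $f_i$, and those $g_i$ for which $i$ is inactive or outside $\cI$. We bound the entropy of these extra data, with constants independent of $\delta$.

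The variable $\omega_i$ takes at most $|\Theta_0|^2+1$ values, so $H(\cI,\omega)\ll n$. By \eqref{word}, $H(f_i)\ll\kappa$. The element $g_i$ is needed with probability at most $3\delta$, and its length has second moment $O((m\kappa)^2)$. By \eqref{word} and Cauchy--Schwarz it contributes $O(1+\sqrt\delta\,m\kappa)$. The total is $O(\sqrt\delta\,y)$. As $h/\chi>d$, we can therefore fix $\delta$ and $c_0>0$ such that
\[
H(X|\cG)\ge d(1+3c_0)y\qquad\text{for all large }n .
\]

Consider two values of $X$ compatible with the same $\cI$ and $\omega$. Their difference equals $b(g)-b(g')$ for two words $g,g'$ of length $O(n)$ with the same linear part. To see this, take a realisation of $\mathcal Z$, and replace each $f_i$ and each inactive $g_i$ by a shortest word in $\supp\mu$ with the same linear part; only finitely many linear parts occur. Since $S_\mu<\infty$, there is $S>1+3c_0$ such that $H_s(X|\cG)=H(X|\cG)$ for all $s\ge Sy$.

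On the other hand, $X$ is bounded independently of $n$, so $H_s(X|\cG)\le ds+O(1)$ for $s\geq0$. Put $c_1=c_0/(2S)$. By telescoping, for each $L$ and all large $n$ there is $s\in[(1+2c_0)y,Sy]$ with
\[
H_{s+L}(X|\cG)-H_s(X|\cG)\ge dc_1L .
\]

\emph{Step 3.} Apply Lemma \ref{steer} with this $s$ and with $\sigma'=\tau_{nm}$. Every good $\xi$ has $\Psi_{\xi,L}(X|\cG)\ge c_1L-C_\eps$. If $L$ is large in terms of $\eps$, then \eqref{dich} with $\eta=c_1/4$ forces $\alpha_{\xi,L}(q)\le\eps$ for all good $\xi$. Also $\rho(q_j)>e^{-y}/R$ for all $j\le\tau_{nm}$. So for large $n$ and all $u\le c_0y$ we obtain
\[
a_L(u,Sy)\le a_L(u,s)\le3\eps .
\]
Given a large $u$, choose $n$ with $u\le c_0y\le2u$. This proves the proposition with $C=2S/c_0$.
\end{proof}

\subsection{Virtually abelian linear parts}\label{secB}
We now prove Theorem \ref{main}(ii). Let $S>S_\mu$ and put $\Sigma=S/\chi$. For large real $y$ put $n=\lfloor y/\chi\rfloor$ and $H_s=H_s(b(q_n)|A(q_n))$. By separation and the moment bound,
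\begin{equation}\label{ends}
H_s\ge hy/\chi-o(y)\quad\text{for }s\ge\Sigma y,\qquad H_s\le ds+O(1)\quad\text{for }s\ge0 .
\end{equation}
In particular $h\le dS_\mu$. So by \eqref{onelog} we have $S_\mu>\chi$, and we can fix $S$ with $h/(d\chi)>1+\log\Sigma$.

Let $\eps>0$ be small. If $B$ is a $(\xi,L)$-free set, we may condition on the indicator of $\{q_n\in B\}$ and use (E1) and (E2). This gives
\[
\alpha_{\xi,L}(q_n)\le1-L^{-1}\Psi_{\xi,L}(b(q_n)|A(q_n))+O(L^{-1}).
\]
With probability tending to $1$, we have $\rho(q_k)>e^{-(1+\eps/2)y}$ for all $k\le n$. Fix $L$ large in terms of $\eps$, and apply Lemma \ref{steer} with $\sigma'=n$ and $s=xy$. Writing $r(x)=1-(1+\eps)/x$, we get for $x\in[1+2\eps,\Sigma]$ and large $y$
\begin{equation}\label{fxy}
a_L\big(r(x)xy,\,xy\big)+L^{-1}\le f(x,y):=1-\frac{H_{xy+L}-H_{xy}}{dL}+3\eps .
\end{equation}
Put $K=1+4\eps$. By \eqref{ends}, if $\eps$ is small and $y$ is large, then
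\[
\int_{1+2\eps}^\Sigma(1-f(x,y))\,dx\ge\frac h{d\chi}-1-2\eps-3\eps\Sigma-o(1)>\int_{1+2\eps}^\Sigma(1-r(x)^K)\,dx ,
\]
because the last integral tends to $\log\Sigma$ as $\eps\to0$.

Let $t$ be large, and average over $y\in[t^{2\eps},t^{1-\eps}]$ with respect to $dy/y$. There is an $x$ for which the mean of $f(x,\cdot)$ is at most $r^K$, where $r=r(x)$. By Jensen's inequality,
\[
\frac1{|\log r|}\int_{t^{2\eps}}^{t^{1-\eps}}\log f(x,y)\,\frac{dy}y\le-K(1-3\eps)\log t .
\]
The left side is the average, over all geometric progressions of ratio $1/r$, of $\sum_i\log f(x,y_i)$, where $y_1<\dots<y_m$ are the terms of the progression in $[t^{2\eps},t^{1-\eps}]$. So some progression satisfies $\prod_if(x,y_i)\le t^{-K(1-3\eps)}$. Put $u_0=rxy_1$ and $u_i=xy_i$. These numbers lie in $[t^\eps,t]$. By \eqref{fxy} they satisfy \eqref{hyp} with exponent $K(1-3\eps)$, which exceeds $1$ for $\eps<1/12$. Proposition \ref{crit} completes the proof.\qed

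\section{Construction of Examples}\label{secX}

\subsection{Absolutely continuous examples}
\begin{proof}[Proof of Corollary \ref{corB}]
The group generated by $\lambda$ is discrete. It is irreducible on $\R$, and on $\mathbb C$ when $\lambda$ is not real. So Theorem \ref{thmA} applies, and the $L^p$ statement follows from \cite[Theorem 1.1]{KK26a}. In case (i) there are no exact overlaps, so $h_\lambda=\log2$. A non-zero root of a non-zero polynomial with coefficients in $\{-1,0,1\}$ is a unit, and the only rational units are $\pm1$. In case (ii) we use the bound $h_\lambda\ge c_0\min\{\log2,\log M_\lambda\}$ from \cite[Theorem 5]{BV20}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corI}]
Suppose that a prime $p$ divides the numerators of both ratios in lowest terms. Then $g_1\Z_p\subset p\Z_p$ and $g_2\Z_p\subset1+p\Z_p$. So the two maps generate a free semigroup, and $h=\log2$.

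In (i) we have $\chi=\frac32\log\lambda^{-1}$. If $\lambda<2^{-2/3}$, then $h<\chi$ and $\nu$ is singular. If $\lambda>2^{-2/3}$, then such a prime exists and Theorem \ref{thmA} applies.

In (ii) we take an odd prime factor of $n$, or $p=2$ if $n$ is a power of $2$. The coefficients of words of length at most $N$ lie in $((n+1)(n+2))^{-N}\Z$, so $S_\mu\le2\log(n+2)$. Also $\chi\le3/(2n)$. Hence
\[
\chi\Big(1+\log^+\frac{S_\mu}\chi\Big)\le\frac3{2n}\Big(1+\log\big(\tfrac43n\log(n+2)\big)\Big).
\]
The right side decreases for $n\ge10$, and at $n=10$ it is less than $0.68<\log2$. So Theorem \ref{thmB} applies.
\end{proof}

\subsection{Singular examples}
\begin{proof}[Proof of Theorem \ref{thmC}]
Let $m$ be large and put $k=2^m$. For $j\ge1$ and $1\le i\le k$ define
\[
n_j=\lfloor k^2e^{50mj/k}\rfloor,\qquad t_i=1+\sum_{j\equiv i\bmod k}2^{-n_j}\in[1,2].
\]
Note that $n_{j+1}-n_j\ge n_j/k$. Let $\zeta$ equal $0$ with probability $2/3$, and each $t_i$ with probability $1/(3k)$. Let $Y$ be a sum of $m$ independent copies of $\zeta$, and let $\mu_m$ be the law of $x\mapsto x/2+Y$. Its self-similar measure $\nu$ is the law of $X=\sum_{l\ge0}2^{-l}Y_l$, with independent copies $Y_l$ of $Y$. Thus $X$ is a sum of $m$ independent identically distributed variables, with values in $[0,4]$ and variance bounded below. This gives the Gaussian limit. Conjugation does not change $h_\mu$, $\chi_\mu$ or $S_\mu$ \cite[Section 7.2]{KK24}.

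\emph{Separation.} Words of different lengths have different ratios. The translation parts of two words of the same length, at most $n$, differ by
\[
\sum_iP_it_i=\sum_iP_i+\sum_jP_{j\bmod k}2^{-n_j},\qquad\text{where }P_i\in2^{-n}\Z,\quad|P_i|\le2m .
\]
Suppose that some $P_i\ne0$ and that $n$ is large. Let $j_0$ be least with $n_{j_0}\ge2kn$, so that $n_{j_0+k}\le e^{O(m)}n$. For some $j_1\in[j_0,j_0+k]$, the partial sum of the right side through $j_1$ is non-zero. Its modulus is at least $2^{-n-n_{j_1}}$, while the remaining terms add up to at most $4m2^{-n_{j_1}-2n}$ in modulus. So the difference is non-zero, and $\log S_{\mu_m}\ll m$.

\emph{Entropy.} Let $N_l\in\Z^k$ count how often each $t_i$ occurs in $Y_l$. We have just seen that $q_n$ determines $\sum_{l<n}2^{-l}N_l$, which in turn determines $N_{n-1}$ modulo $2$. Conditioning on $N_{n-1}$ and using induction gives $H(q_n)\ge nH(N_0\bmod2)$. With probability at least $1/2$, the non-zero summands of $Y_0$ are distinct and their number $s$ is at least $m/6$. Given this event and $s$, the vector $N_0\bmod2$ is uniform on $\binom ks\ge(k/m)^{m/6}$ values. Hence $h_{\mu_m}\gg m^2$. As $|\chi_{\mu_m}|=\log2$, the stated inequality follows.

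\emph{Singularity.} We use a test function of the kind familiar from Riesz products. Write $e(x)=e^{2\pi\sqrt{-1}x}$, and let $\|\cdot\|$ be the distance to $\Z$. A binary digit $2^{-a}$ of $t_i$ contributes to $\|2^ut_i\|$ only when $u<a$, and then by at most $2^{u-a}$. So for $N\ge1$,
\[
\Phi(N):=\sum_{i=1}^k\ \sum_{u\in\Z,\,u\le N}\|2^ut_i\|\le3k+\#\{j:n_j\le N\}\le3k+\frac{k\log N}{50m}.
\]
Since $1-x\ge e^{-2x}$ on $[0,2/3]$, we have
\[
|\E e(\xi\zeta)|\ge1-\frac1{3k}\sum_i(1-\cos2\pi\xi t_i)\ge\exp\Big(-\frac5k\sum_i\|\xi t_i\|\Big).
\]
Therefore $|\E e(2^NX)|\ge e^{-5m\Phi(N)/k}\gg_mN^{-1/10}$. Choose unimodular $z_N$ so that $F_n(x)=\sum_{N=1}^nz_Ne(2^Nx)$ satisfies $\E F_n(X)\gg_mn^{9/10}$.

Changing one $Y_l$ changes $F_n(X)$ by $O_m(\Phi(n))=O_m(\log n)$ if $l\le n$, and by $O_m(2^{n-l})$ if $l>n$. The Efron--Stein inequality gives $\Var F_n(X)\ll_mn(\log n)^2$. So the set $\{|F_n|\ge n^{4/5}\}$ has $\nu$-measure tending to $1$. Since $\int_0^1|F_n|^2=n$, its Lebesgue measure inside the interval $[0,4m]$, which contains $\supp\nu$, tends to $0$. Hence $\nu$ is singular.
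\end{proof}

\end{document}
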